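# Dimension-Free Gaussian and Bootstrap Approximations for Maxima of Sums, with Sharp Rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known Gaussian and bootstrap approximations to the max statistic deteriorate with the logarithm of the number of coordinates. We remove the number of coordinates from the problem. For bounded independent vectors with arbitrary correlations, we bound the Wasserstein error of both approximations in terms of the fat-shattering dimension alone. The Gaussian bound is sharp for every class of coordinates, up to powers of $\log n$. In particular, suprema of empirical processes over classes with uniform entropy of order $\delta^{-\beta}$ can be approximated at nearly the rate $n^{-1/2}$ if $\beta\le1$, and at nearly the rate $n^{1/2-1/\beta}$ if $1<\beta<2$. The proof introduces a chaining argument along a reversible Markov chain on the set of maximizers.

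*MSC2020:* 60F05, 60F17, 62E17. *Keywords:* bootstrap, central limit theorem, chaining, empirical process, fat-shattering dimension.

## 1. Introduction

Consider independent random vectors $X_1,\dots,X_n$ with common mean $\mu$ and values in a set $\mathcal X\subset[-1,1]^p$. For $a\in\mathbb R^p$, put
$$T_n=\max_{j\le p}(S_{nj}+a_j),\qquad S_n=\frac1{\sqrt n}\sum_{i=1}^n(X_i-\mu).$$
Simultaneous confidence bands, multiple tests and tests of moment inequalities all require the law of $T_n$. The usual substitute is the law of $T_n^G=\max_j(G_j+a_j)$, where $G$ is centered Gaussian with the covariance of $S_n$, or a bootstrap version of it.

Chernozhukov, Chetverikov and Kato [5, 7] showed that the error of this substitution depends on $p$ only through $\log p$. Together with Koike [8], they obtained the Kolmogorov bound $(\log^5(pn)/n)^{1/4}$ and raised the question of sharpness in $n$ and in $p$. Gao and Zhang [11] reached the power $n^{-1/3}$. The power $n^{-1/2}$ was reached by Lopes and Masini [14] and by Chernozhukov, Chetverikov, Kato and Koike [9]; see also [20]. The worst case is now understood: $T_n$ can be displaced by about $\log p/\sqrt n$, which gives a Kolmogorov error of about $\log^{3/2}p/\sqrt n$.

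In many applications, however, $p$ is an artifact. The coordinates are values $f(W_i)$ of functions in an infinite class, and $T_n$ is the supremum of an empirical process. The standard approach [6] passes to a finite net and pays for the logarithm of its size. For a class with uniform entropy $\delta^{-\beta}$, even the optimal cost $\log p/\sqrt n$ then gives only
$$\inf_\delta\big(\delta^{1-\beta/2}+\delta^{-\beta}/\sqrt n\big)\asymp n^{-(2-\beta)/(4+2\beta)},\tag{1}$$
which is $n^{-1/6}$ for $\beta=1$. Rates under entropy conditions are an old problem in the theory of the central limit theorem in Banach spaces [15]. Strong approximations of the whole process [12, 16] can be fast for special classes, but they are necessarily slow already for Euclidean balls [4].

In this paper we identify the quantity that replaces $\log p$. Let $v(\delta)$ be the fat-shattering dimension of the coordinates on $\mathcal X$, defined in Section 2.2, and set
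$$\Delta_n=\frac1{\sqrt n}+\sup_{0<\delta\le1}\ \delta\,\min\Big\{\frac{v(\delta)}{\sqrt n},\sqrt{v(\delta)}\Big\}.\tag{2}$$
Under mild conditions, we prove that $T_n$ and $T_n^G$ can be coupled so that
$$\mathrm E|T_n-T_n^G|\le C\Delta_n\log^cn,\tag{3}$$
with no dependence on $p$. The same bound holds for the empirical bootstrap and for the Gaussian and Rademacher multiplier bootstraps. Conversely, for *every* $\mathcal X$, some distribution on $\mathcal X$ and some $a$ produce an error of order $\Delta_n$, up to logarithms and an additive $n^{-1/2}$.

Since $v(\delta)\le\log_2p$, the bound (3) contains the rate $\log p/\sqrt n$, up to powers of $\log n$. For uniform entropy $\delta^{-\beta}$, it replaces (1) by
$$n^{-1/2}\quad(0<\beta\le1),\qquad n^{1/2-1/\beta}\quad(1<\beta<2).\tag{4}$$
Thus the parametric rate survives well beyond VC classes, and it is lost exactly at $\beta=1$.

The difficulty is that approximation errors, unlike suprema, are not evidently subadditive along a chain of nets. Fine-scale fluctuations influence which coarse cluster attains the maximum. We therefore write the Hessian of the smoothed statistic as the Dirichlet form of a reversible Markov chain and decompose it over time scales. We then replace the nets by deformed copies of the index set, which respect the monotonicity needed to control the drift of the chain.

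Several ingredients have precedents. Log-concavity of Gaussian facet measures is used by Lopes and Masini [14], and Lemma 3.1 is in the same spirit. Chaining with mutual information appears in [2]. Maurey's sampling method was applied to quadratic processes in [17]. The martingale embedding in Lemma 4.2 follows [10], and the counting argument in our lower bound adapts one in [1].

Section 2 states the results. Section 3 develops the chaining argument, and Section 4 derives the results from it. The Appendix lists the facts that we cite.

### 1.1. Notation

We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms, and $\|V\|=(\mathrm E|V|^2)^{1/2}$ for a random vector $V$. Products and scalar functions of vectors act coordinatewise. The vector $g$ has the standard Gaussian law $\gamma$, and $\varepsilon$ is a vector of independent Rademacher variables. Relative entropy is denoted by $\mathrm{KL}$. Finally, $\mathcal N(\mathcal T,\delta)$ is the least number of sets of $|\cdot|_\infty$-diameter at most $\delta$ that cover $\mathcal T$. We assume $n\ge3$.

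## 2. Main Results

### 2.1. Gaussian and Bootstrap Approximations

For random vectors $U,V$ in $\mathbb R^p$, define
$$\varrho(U,V)=\sup_{a\in\mathbb R^p}\sup_\psi\Big|\mathrm E\psi\big(\max_j(U_j+a_j)\big)-\mathrm E\psi\big(\max_j(V_j+a_j)\big)\Big|,$$
where $\psi$ ranges over 1-Lipschitz functions. By Kantorovich duality, the inner supremum is the least expected distance between the two maxima over all couplings.

Let $S_n^*=n^{-1/2}\sum_iX_i^*$. In the *empirical bootstrap*, the $X_i^*$ are drawn with replacement from $X_1-\bar X_n,\dots,X_n-\bar X_n$. In the *multiplier bootstrap*, $X_i^*=e_i(X_i-\bar X_n)$, with independent Gaussian or Rademacher weights $e_i$. The law of $S_n^*$ is always conditional on the data. The critical values $c_{1-\alpha}^G$ and $c_{1-\alpha}^B$ are the $(1-\alpha)$th quantiles of $T_n^G$ and of $\max_j(S_{nj}^*+a_j)$.

### 2.2. Regularity Conditions

Points $x_1,\dots,x_v\in\mathcal X$ are *$\delta$-shattered* if there are levels $s_1,\dots,s_v$ such that, for each $\sigma\in\{-1,1\}^v$, some index $j$ satisfies $\sigma_i(x_{ij}-s_i)\ge\delta$ for all $i\le v$. The fat-shattering dimension $v(\delta)$ is the largest such $v$. Fix constants $b>0$ and $\beta\in[1,2)$.

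**Condition D:** *For all $\delta\in(0,1]$, we have $v(\delta)\le n\delta^{-\beta}$.*

**Condition M:** *For all $j\le p$, we have $n^{-1}\sum_i\operatorname{Var}(X_{ij})\ge b^2$.*

Condition D only serves to make very fine scales negligible. Because of the factor $n$, it allows the class to grow with the sample. Neither condition restricts $p$ or the correlations.

### 2.3. Main Results

In this section, $c$ is an absolute constant and $C$ depends only on $b$ and $\beta$.

**Theorem 2.1 (Gaussian Approximation).** *Under Conditions D and M,*
$$\varrho(S_n,G)\le C\Delta_n\log^cn.$$

**Theorem 2.2 (Bootstrap Approximation).** *Under Conditions D and M, each bootstrap of Section 2.1 satisfies, with probability at least $1-1/n$,*
$$\varrho(S_n^*,S_n)\le C\Delta_n\log^cn.$$

Our third result shows that $\Delta_n$ is the correct rate for each individual class. It needs no lower bound on the variances. Let $\mathcal E_n(\mathcal X)$ be the supremum of $|\mathrm ET_n-\mathrm ET_n^G|$ over all $a\in\mathbb R^p$ and all laws of i.i.d. observations in $\mathcal X$.

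**Theorem 2.3 (Sharpness for Every Class).** *Under Condition D,*
$$\frac{\Delta_n}{C\log^2n}\le\mathcal E_n(\mathcal X)+\frac1{\sqrt n}\le C\Delta_n\log^cn,$$
*where $C$ depends only on $\beta$.*

Adding one independent random sign to all coordinates of each $X_i$ enforces Condition M and leaves the expected maxima unchanged. Hence Theorem 2.1 is sharp in the same sense.

Since $p$ does not enter the bounds, they extend to infinite classes.

**Corollary 2.1 (Suprema of Empirical Processes).** *Let $W_1,\dots,W_n$ be i.i.d. with law $P$. Let $\mathcal F$ be a countable class of measurable functions with $|f|\le1$ and $\operatorname{Var}_Pf\ge b^2$. Suppose that its fat-shattering dimension is at most $A\delta^{-\beta}$, where $1\le A\le n$. Let $\mathbb G_n$ be the empirical process and $\mathbb G_P$ the $P$-Brownian bridge. For every bounded $a\colon\mathcal F\to\mathbb R$, there is a coupling such that*
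$$\mathrm E\Big|\sup_f\{\mathbb G_nf+a(f)\}-\sup_f\{\mathbb G_Pf+a(f)\}\Big|\le CA^{1/\beta}n^{1/2-1/\beta}\log^cn.$$

*Proof.* The inequality $\min(x,\sqrt x)\le x^{1/\beta}$, with $x=v(\delta)/n$, gives $\Delta_n\le2A^{1/\beta}n^{1/2-1/\beta}$. Apply Theorem 2.1 to finite subclasses and use monotone convergence. ∎

A $\delta$-shattered set of size $v$ yields exponentially many (in $v$) functions that are $\delta$-separated in the empirical $L^2$ norm. So uniform entropy of order $\delta^{-\beta}$ implies $v(\delta)=O(\delta^{-\beta})$, and (4) follows.

For example, suppose that the upper level sets of all $f\in\mathcal F$ lie in a VC class of dimension $d$. This covers monotone functions of a linear index, with the link and the index both unknown. Grouping shattered points by their levels gives $v(\delta)\le d\lceil2/\delta\rceil$. The rate is then $d/\sqrt n$ up to logarithms, for every $P$.

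The theorems also control tests that use an incremental factor, as considered in [8].

**Corollary 2.2 (Rejection Probabilities).** *Under Conditions D and M, for either critical value $c_{1-\alpha}$ and every $\eta>0$,*
$$\mathrm P(T_n>c_{1-\alpha}+\eta)\le\alpha+C\eta^{-1}\Delta_n\log^cn+1/n.$$

*Proof.* Take $\psi$ to be a ramp of width $\eta$. When the relevant distance is at most $r$, this shows that $c_{1-\alpha}+\eta$ is at least the $(1-\alpha-r/\eta)$th quantile of $T_n$. ∎

**Remark 2.1 (What Remains Open).** Our rates are sharp in the Wasserstein distance. If $T_n^G$ has a density bounded by $M$, they give the Kolmogorov bound $(2M\varrho(S_n,G))^{1/2}$, which we do not claim to be sharp. We have also not optimized $c$. When $v(\delta)$ is of order $\log p$ at a fixed scale, the Kolmogorov bounds of [9] remain preferable.

## 3. Main Theoretical Arguments

### 3.1. A Uniform Bound on Gaussian Hessians

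Let $N\ge3$ and $\Gamma\ge1$. Call a finite set $\mathcal T\subset[-1,1]^N$ *$\Gamma$-regular* if
$$\log\mathcal N(\mathcal T,\delta)\le\Gamma/\delta\quad\text{for all }\delta\in(0,1].$$
Up to logarithms, the best $\Gamma$ is one plus Talagrand's functional $\gamma_1(\mathcal T,|\cdot|_\infty)$; see [19]. Let $\mathcal C(\mathcal T)$ consist of the functions
$$\Phi(x)=\psi\Big(\max_{t\in\mathcal T}\{\langle t,x\rangle+a_t\}\Big),\qquad a\in\mathbb R^{\mathcal T},\ \psi\text{ 1-Lipschitz}.$$
This class is closed under $\Phi\mapsto\lambda^{-1}\Phi(x_0+\lambda\,\cdot)$ for $\lambda>0$. The diagonal of the expected Hessian of $\Phi$ is
$$h_\Phi=\mathrm E[(g^2-1)\Phi(g)]=\mathrm E[g\,\nabla\Phi(g)]\in[-1,1]^N.$$

We write $x\lessapprox y$ for $x\le Cy\log^cN$ with an absolute exponent $c$. A positive number is *moderate* if it lies between two fixed powers of $N$. The constant $C$ may depend on these powers and on the constant $K$ below.

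**Theorem 3.1 (Rademacher Complexity of Hessians).** *Let $\mathcal T$ be $\Gamma$-regular. Suppose that, for some $s,K\ge1$,*
$$s\le|t|\le Ks\ \text{ for all }t\in\mathcal T,\qquad\mathrm E\max_{t\in\mathcal T}|\langle g,t\rangle|\le Ks\sqrt\Gamma.\tag{5}$$
*Then*
$$\mathrm E\sup_{\Phi\in\mathcal C(\mathcal T)}|\langle\varepsilon,h_\Phi\rangle|\lessapprox\Gamma.$$

Section 3.2 constructs the deformed copies of $\mathcal T$. Section 3.3 uses them to bound the squared drift of an exchangeable pair. Section 3.4 expresses $h_\Phi$ through such squared drifts.

### 3.2. Log-Concave Partitions of Gaussian Space

**Lemma 3.1 (Reverse Entropy Inequality).** *Let $q_j$ be finitely many smooth, positive, log-concave functions on $\mathbb R^N$ with $\sum_jq_j=1$ and $|\nabla\log q_j|\le\Lambda$. Put $\pi_j=\mathrm Eq_j(g)$ and $\gamma_j=q_j\gamma/\pi_j$, and let $m_j$ be the mean of $\gamma_j$. Then*
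$$\sum_j\pi_j\mathrm{KL}(\gamma_j\|\gamma)\le1+\log(1+\Lambda^2)\sum_j\pi_j|m_j|^2.$$

*Proof.* Let $B$ be a Brownian motion. Put $p_j(u,x)=\mathrm Eq_j(x+\sqrt{1-u}\,g)$ and $J(u)=\sum_j\mathrm E[|\nabla p_j|^2/p_j]$, with all functions evaluated at $(u,B_u)$. By Itô's formula, the left-hand side equals $\frac12\int_0^1J(u)\,du$, and
$$J'(u)=\sum_j\mathrm E\big[p_j\operatorname{tr}\{(\nabla^2\log p_j)^2\}\big].$$
We have $0\preceq-\nabla^2\log p_j\preceq(1-u)^{-1}\mathrm{Id}$. The first inequality is Prékopa's theorem, and the second holds for every Gaussian convolution. Since $\sum_jp_j=1$, we also have $\sum_j\mathrm E[p_j\operatorname{tr}(-\nabla^2\log p_j)]=J(u)$.

Therefore $J'(u)\le J(u)/(1-u)$, so $J(u)\le J(0)/(1-u)$. Moreover, $J(0)=\sum_j\pi_j|m_j|^2$ and $J\le\Lambda^2$. Split the integral at $1-u=1/(1+\Lambda^2)$. ∎

The next lemma moves each point of $\mathcal T$ by about $\delta$. The new point can be recovered almost exactly from about $\Gamma/\delta$ nats of information, as with rounding to a net. Unlike a rounding error, the displacement is a monotone function of a Gaussian barycenter. Write $\ell(x)=\operatorname{arsinh}(Nx)$.

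**Lemma 3.2 (Deformed Index Set).** *Let $\mathcal T$ be $\Gamma$-regular and let $\nu$ be a law on $\mathcal T$. Let $\Gamma$, $1+\log|\mathcal T|$, $\delta\le1$ and $\iota$ be moderate, and put $L=\Gamma/\delta$. There are a smooth function $F$ and, for each $t\in\mathcal T$, a number $b_t$ and a law $\gamma_t$ with mean $m_t$, such that the points $\bar t=t-\delta\,\ell(m_t)$ have the following properties.*

1. *$\max_t|m_t|^2\lessapprox L$ and $\max_t|t-\bar t|_\infty\lessapprox\delta$.*
2. *$\sum_t\nu_t\mathrm{KL}(\gamma_t\|\gamma)\lessapprox L$ and $\sum_t\nu_t\gamma_t\le3\gamma$.*
3. *$F(x)\ge\langle x,\bar t\rangle+b_t$ for all $x$ and $t$. If $t\sim\nu$ and $U\sim\gamma_t$ given $t$, then*
$$\mathrm E[F(U)-\langle U,\bar t\rangle-b_t]\le\iota,\qquad\|\nabla F(U)-\bar t\|\le\iota.$$

*Proof.* **Step 1.** We construct the objects by a fixed point argument. Partition $\mathcal T$ into $J\le e^L$ clusters of diameter at most $\delta$, and let $[t]$ denote the cluster of $t$. Let $\vartheta$ be a large negative power of $N$.

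Start from arbitrary vectors $m_t\in[-\vartheta^{-2},\vartheta^{-2}]^N$ and a law $\pi$ on $\mathcal T$ with $\pi_t\ge1/(3|\mathcal T|)$. Put $\bar t=t-\delta\ell(m_t)$ and
$$F(x)=\vartheta\log\sum_te^{(\langle x,\bar t\rangle+b_t)/\vartheta},\qquad q_t(x)=e^{(\langle x,\bar t\rangle+b_t-F(x))/\vartheta},\qquad q_t^\circ=\frac{q_t}{\sum_{u\in[t]}q_u}.$$
Here $b$ minimizes $\mathrm EF(g)-\sum_t\pi_tb_t$ subject to $\sum_tb_t=0$. This function is strictly convex and coercive, so $b$ depends continuously on $(m,\pi)$, and $\mathrm Eq_t(g)=\pi_t$. Both $q_t$ and $q_t^\circ$ are log-concave. Set $\gamma_t=q_t\gamma/\pi_t$, $\pi_t^\circ=\mathrm Eq_t^\circ(g)$ and $\gamma_t^\circ=q_t^\circ\gamma/\pi_t^\circ$.

Now replace $m_t$ by the mean of $\gamma_t$, and replace $\pi_t$ by $\frac13(\nu_t+\pi_t^\circ/J+1/|\mathcal T|)$. By Gaussian integration by parts, the new mean has maximum norm at most $2\vartheta^{-1}\max_u|\bar u|_\infty\le\vartheta^{-2}$. So this is a continuous map of a compact convex set into itself. By Brouwer's theorem it has a fixed point, which we use from now on. At the fixed point, $m_t$ is the mean of $\gamma_t$, and
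$$\nu_t\le3\pi_t,\qquad\pi_t^\circ\le3J\pi_t.\tag{6}$$

**Step 2.** We bound $m_t$ by a maximum principle. Let $m_t^\circ$ be the mean of $\gamma_t^\circ$, and put $e_t=m_t-m_t^\circ$. By (6), $d\gamma_t/d\gamma_t^\circ\le3J$. Lemma A.2 then gives
$$|e_t|^2\le2\log(3J)\le5L\quad\text{for every }t.\tag{7}$$
Integration by parts also gives
$$m_t^\circ=\vartheta^{-1}\sum_{u\in[t]}\Big(\int q_u^\circ\,d\gamma_t^\circ\Big)(\bar t-\bar u).$$
Let $(Z_y)_{y\ge0}$ be the Markov chain on a cluster with jump rates $\vartheta^{-1}\int q_u^\circ\,d\gamma_t^\circ$, started at $t$. The display says that $\bar Z_y$ has drift $e_{Z_y}-m_{Z_y}$. Hence, for every coordinate $i$ and bounded stopping time $\sigma$,
$$\mathrm E\int_0^\sigma e_{Z_y,i}\,dy=\mathrm E\Big[\bar Z_{\sigma,i}-\bar t_i+\int_0^\sigma m_{Z_y,i}\,dy\Big].\tag{8}$$

Suppose that $m_{t,i}\ge r\ge16/N$. Let $\sigma$ be the first time at which $m_{Z_y,i}\le r/16$, truncated at $S=C_1\delta\log N/r$. We claim that the bracket in (8) is always at least $\delta$.

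- If $m_{Z_\sigma,i}\le r/16$, the integral is nonnegative. Also $\ell(r)-\ell(r/16)\ge2$ and the cluster has diameter at most $\delta$, so $\bar Z_{\sigma,i}-\bar t_i\ge\delta$.
- Otherwise the integral is at least $Sr/16$, while $\bar Z_{\sigma,i}-\bar t_i\ge-C\delta\log N$. The claim follows for large $C_1$.

The case $m_{t,i}\le-r$ is symmetric. Thus the vector $S^{-1}\mathrm E\int_0^S(|e_{Z_y,i}|)_{i\le N}\,dy$ is at least $r/(C_1\log N)$ in each coordinate where $|m_{t,i}|\ge r$. By (7), its squared norm is at most $5L$. Therefore
$$r^2\,\#\{i:|m_{t,i}|\ge r\}\lessapprox L.$$
Summing over dyadic $r$ between $16/N$ and $\vartheta^{-2}$ proves property 1.

**Step 3.** Property 2 follows from property 1, Lemma 3.1 and (6). For property 3, first take $t\sim\pi$. Then $U\sim\gamma$, and $t$ has law $q_t(U)$ given $U$. Consequently,
$$\mathrm E[F(U)-\langle U,\bar t\rangle-b_t]=-\vartheta\,\mathrm E\log q_t(U)\le\vartheta\log|\mathcal T|,$$
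$$\|\nabla F(U)-\bar t\|^2=\vartheta\,\mathrm E\operatorname{tr}\nabla^2F(g)=\vartheta\,\mathrm E\langle g,\nabla F(g)\rangle\lessapprox\vartheta N.$$
The integrands are nonnegative, so passing from $\pi$ to $\nu$ costs a factor of 3. Take $\vartheta$ small enough. ∎

### 3.3. Drifts of Exchangeable Pairs

Throughout this subsection, $\mathcal T$ is $\Gamma$-regular, and $\Gamma$ and $1+\log|\mathcal T|$ are moderate. Let $\omega$ be a random element with finitely many values. Let $(t,t')$ be an exchangeable pair in $\mathcal T$ such that $t$ is a function of $\omega$. Its *drift* is
$$d=\mathrm E[t-t'\mid\omega].$$

An *observation* is a random element $Y$ generated from $\omega$ by a Markov kernel. Its *cost* $I(Y)$ is its mutual information with $\omega$. Separate observations are generated independently given $\omega$, so the cost of a combined observation is at most the sum of the costs. We assume that, for some moderate $\tau$,
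$$\|\mathrm E[d\mid Y]\|\le\tau\sqrt{I(Y)+\Gamma}\quad\text{for every observation }Y.\tag{9}$$

We will use the following chaining inequality. Let $\xi$ be a function of $\omega$ that satisfies (9) in place of $d$, with constant $\tau_\xi$. Let $V_{-1}=0$, and suppose that each pair $(V_{k-1},V_k)$ is a function of an observation of cost at most $2^kI$, where $I\ge\Gamma$. Conditioning each increment on its observation gives, for any random vector $V$,
$$\mathrm E\langle\xi,V\rangle\le\tau_\xi\sum_{k=0}^{k_*}\sqrt{2^{k+1}I}\,\|V_k-V_{k-1}\|+\|\xi\|\,\|V-V_{k_*}\|.\tag{10}$$

**Lemma 3.3 (Recovering the Deformed Drift).** *Apply Lemma 3.2 with $\nu$ the law of $t$ and $\iota$ a sufficiently large negative power of $N$. Put $D=\mathrm E[\bar t-\bar t'\mid\omega]$. There are nested observations $Y^{(r)}$, $1\le r\le2N$, such that*
$$I(Y^{(r)})\lessapprox rL,\qquad\|D-\mathrm E[D\mid Y^{(r)}]\|\lessapprox\tau\sqrt{L/r}.$$

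*Proof.* Let $Y_0\sim\gamma_t$ given $\omega$. By Lemma 3.2, $I(Y_0)\lessapprox L$ and $\|\nabla F(Y_0)-\bar t\|\le\iota$.

**Step 1.** We show that
$$\mathrm E\langle m_t,D\rangle\lessapprox\tau L.\tag{11}$$
By exchangeability and the monotonicity of $\ell$,
$$\mathrm E\langle m_t,D\rangle=\mathrm E\langle m_t,d\rangle-\tfrac\delta2\,\mathrm E\langle m_t-m_{t'},\ell(m_t)-\ell(m_{t'})\rangle\le\mathrm E\langle m_t,d\rangle.$$
We have $m_t=N^{-1}\sinh((t-\bar t)/\delta)$. Define $V_k$ by the same formula with three changes. Replace $t$ by its representative in a minimal cover of $\mathcal T$ at scale $2^{-k}\delta$. Replace $\bar t$ by $\nabla F(Y_0)$. Clip the argument of $\sinh$ at $\pm\ell(\max_u|m_u|)$.

The pair $(V_{k-1},V_k)$ has cost $\lessapprox2^kL$. Since $|\sinh(x+y)-\sinh x|\le e|y|\cosh x$ for $|y|\le1$, we get
$$\|V_k-m_t\|\lessapprox(2^{-k}+\iota/\delta)\sqrt L.$$
Apply (10) with $\xi=d$ and a moderate $2^{k_*}\ge N/\tau$. For small $\iota$, this proves (11).

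**Step 2.** Put $x=-D$. Let $Y$ be an observation that includes $Y_0$, and set $\hat x=\mathrm E[x\mid Y]$ and $R(Y)=\|x-\hat x\|$. We show that there are numbers $0\le\lambda\lessapprox\tau L$ and $\kappa\lessapprox\sqrt L$ such that
$$\mathrm E\langle\zeta,x\rangle\le\lambda+\kappa R(Y)\tag{12}$$
whenever $\zeta$ is standard Gaussian and independent of $Y$, however it is coupled with $\omega$.

Let $U\sim\gamma_t$ be a fresh observation. Apply Lemma A.3 conditionally on $Y$ and use the convexity of relative entropy. This gives a vector $U'$ such that $(U',Y)$ has the law of $(U,Y)$ and
$$\|U'-\zeta\|^2\le2\,\mathrm E\,\mathrm{KL}(\gamma_t\|\gamma)\lessapprox L.$$
Draw $t'$ given $\omega$, independently of everything else. Since $t$ and $t'$ have the same law, property 3 yields
$$\mathrm E\langle U',\bar t'\rangle\le\mathrm EF(U')-\mathrm Eb_{t'}=\mathrm EF(U)-\mathrm Eb_t\le\mathrm E\langle U,\bar t\rangle+\iota.$$
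The vector $\bar t$ is within $\iota$ of a function of $Y$, and $\|U\|=\|U'\|\le\sqrt{3N}$. Hence $\mathrm E\langle U',\bar t\rangle\ge\mathrm E\langle U,\bar t\rangle-4\sqrt N\iota$. Subtracting gives $\mathrm E\langle U',x\rangle\le5\sqrt N\iota$.

On the other hand,
$$-\mathrm E\langle U',\hat x\rangle=-\mathrm E\langle m_t,\hat x\rangle\le\mathrm E\langle m_t,D\rangle+\|m_t\|R(Y).$$
Finally,
$$\mathrm E\langle\zeta,x\rangle=\mathrm E\langle\zeta,x-\hat x\rangle\le\mathrm E\langle U',x-\hat x\rangle+\|U'-\zeta\|R(Y).$$
These bounds and (11) prove (12).

**Step 3.** Put $\sigma_k=2^k\min(1/N,1/\tau)$. For $k\ge1$, let $Y_k=(Y_{k-1},\sigma_kx+\zeta_k)$, with fresh standard Gaussian vectors $\zeta_k$. Write $R_k=R(Y_k)$. Gaussian integration by parts gives
$$\sigma_kR_k^2=\mathrm E\langle\zeta_k,\mathrm E[x\mid Y_k]\rangle=\mathrm E\langle\zeta_k,x(\tilde\omega)\rangle,$$
where $\tilde\omega$ is a new draw from the conditional law of $\omega$ given $Y_k$. The pair $(\tilde\omega,Y_{k-1})$ has the law of $(\omega,Y_{k-1})$, and $\zeta_k$ is independent of $Y_{k-1}$. So (12) applies. In terms of $z_k=\sigma_kR_k$, it reads
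$$z_k^2\le\lambda\sigma_k+2\kappa z_{k-1}\le\lambda\sigma_k+2\kappa^2+z_{k-1}^2/2.$$
Since $z_0\lessapprox1$, we may assume $\kappa\ge z_0$. By induction, $z_k^2\le2\lambda\sigma_k+4\kappa^2$.

The usual bound for a Gaussian channel gives $I(Y_k)-I(Y_{k-1})\le\sigma_k^2R_{k-1}^2/2=2z_{k-1}^2$. Take $Y^{(r)}=Y_k$, where $r/\tau\le\sigma_k<2r/\tau$. Then $k\lessapprox1$ and $z_j^2\lessapprox rL$ for all $j\le k$, which gives both claims. ∎

**Proposition 3.1 (Squared Drift).** *Suppose that (9) holds and that the Rademacher vector $\varepsilon$ is a function of $\omega$. Then $\mathrm E\langle\varepsilon,d^2\rangle\lessapprox\tau\Gamma$.*

*Proof.* Let $\delta_l=2^{-l}$ and $L_l=\Gamma/\delta_l$ for $0\le l\le l_*$, where $\delta_{l_*}\le\tau/N$ is moderate. Apply Lemma 3.3 at each scale, and mark the resulting objects with the subscript $l$. Define
$$u_l=D_l+\mathrm E[d-D_l\mid Y_l^{(1)}].$$
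At level $l=-1$, use $\bar t=0$ and trivial observations, so that $u_{-1}=\mathrm Ed=0$. By Lemma 3.2, Lemma 3.3 and (9),
$$|d-u_l|_\infty\lessapprox\delta_l,\qquad\|u_l\|\lessapprox\tau\sqrt{L_l}.$$
In particular, $\mathrm E\langle\varepsilon,d^2-u_{l_*}^2\rangle\lessapprox N\delta_{l_*}\le\tau$. It therefore suffices to prove, for each $l$, that
$$\mathrm E\langle\varepsilon,AB\rangle\lessapprox\tau\Gamma,\qquad\text{where }A=u_l+u_{l-1},\quad B=u_l-u_{l-1}.$$

Fix an integer $r\le2N$. Obtain $A_r$ from $A$ by replacing the leading terms $D_l$ and $D_{l-1}$ with their conditional means given $Y_l^{(r)}$ and $Y_{l-1}^{(r)}$. Then $A_r$ has cost $\lessapprox rL_l$, and $\|A-A_r\|\lessapprox\tau\sqrt{L_l/r}$.

To approximate $B$, note that $D_l-D_{l-1}$ is the conditional mean, given $\omega$, of
$$(\bar t_l-\bar t_{l-1})-(\bar t'_l-\bar t'_{l-1}).$$
The coordinates of this vector are $\lessapprox\delta_l$ in absolute value. In one *trial*, draw $t'$ given $\omega$, estimate each of the four terms by its $\nabla F(U)$ from Lemma 3.2, and clip the result at the known bound. A trial has cost $\lessapprox L_l$, and its conditional mean is within $4\iota$ of $D_l-D_{l-1}$ in the norm $\|\cdot\|$.

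Obtain $B_r$ from $B$ by replacing $D_l-D_{l-1}$ with the average of $r$ trials. Then $B_r$ has cost $\lessapprox rL_l$, and $|B_r|_\infty\lessapprox\delta_l$. Given $\omega$ and the observations that define $A$, each coordinate of $B_r$ has variance $\lessapprox\delta_l^2/r$. For small $\iota$, it follows that
$$\|AB-A_rB_r\|\le\|A(B-B_r)\|+\|(A-A_r)B_r\|\lessapprox\tau\delta_l\sqrt{L_l/r}.$$
Also, $\|AB\|\lessapprox\tau\delta_l\sqrt{L_l}$. By Lemma A.2, (10) applies to $\xi=\varepsilon$ with $\tau_\xi=\sqrt2$. Take $V_k=A_{2^k}B_{2^k}$ and $N\le2^{k_*}\le2N$. Each term of (10) is $\lessapprox\tau\delta_lL_l=\tau\Gamma$. ∎

### 3.4. Proof of Theorem 3.1

**Step 1.** We begin with reductions and smoothing. We may assume $\Gamma\le N$, since otherwise the claim is trivial. Replacing $\mathcal T$ by a subset that is an $N^{-3}$-net changes each $\langle\varepsilon,h_\Phi\rangle$ by $O(1)$. So we may assume $\log|\mathcal T|\le CN\log N$.

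A 1-Lipschitz function is the difference of two nondecreasing 1-Lipschitz functions. By symmetry, it suffices to bound $\mathrm E\langle\varepsilon,h_\Phi\rangle$ from above, where $a$ and $\psi$ are arbitrary functions of $\varepsilon$ and $0\le\psi'\le1$. Fix $\varepsilon$ in Steps 1–3.

Enumerate $\mathcal T=\{t_j\}$. Put $\lambda_j=s/|t_j|\in[1/K,1]$ and $w_j=\lambda_jt_j$. All $w_j$ have length $s$, and they form a $C\Gamma$-regular set. With $\theta=N^{-3}$, define
$$E_j(x,y)=e^{\lambda_j(\langle t_j,x\rangle+a_j-y)/\theta},\qquad k=e^{-\sum_jE_j},\qquad r_j=kE_j/\theta.$$
The function $y\mapsto k(x,y)$ is the distribution function of the maximum after independent Gumbel perturbations of scales $\theta/\lambda_j$. Its density is $\sum_j\lambda_jr_j$. Thus $\int\psi(y)\partial_yk(x,y)\,dy$ is uniformly within $C\theta N\log N$ of $\Phi(x)$, and we may use it in place of $\Phi$. Differentiating it gives
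$$h_\Phi=\sum_jw_j\,\mathrm E[gR_j(g)],\qquad R_j(x)=\int\psi'(y)r_j(x,y)\,dy,\qquad\sum_jR_j\le K.\tag{13}$$

**Step 2.** We identify a Dirichlet form. Taking expectations at $x=g$, put
$$H_{jl}(y)=\theta^{-2}\mathrm E[kE_jE_l],\qquad\kappa_j(y)=\sum_lH_{jl}(y)-\theta^{-1}\mathrm Er_j.$$
The array $H$ is symmetric and nonnegative. Integration by parts gives
$$\mathrm E[gr_j]=\sum_lH_{jl}(w_j-w_l)-\kappa_jw_j.\tag{14}$$
Take the inner product with $w_j$. Since $\langle w_j,w_j-w_l\rangle\ge0$, we get $s^2\kappa_j\ge-\mathrm E[\langle g,w_j\rangle r_j]$. By (5), the negative parts therefore satisfy
$$\sum_j\lambda_j\int\kappa_j^-\,dy\le s^{-2}\,\mathrm E\max_j|\langle g,w_j\rangle|\le K\sqrt\Gamma/s.$$
The symmetry of $H$ gives $\sum_j\lambda_j\kappa_j=\partial_y\sum_j\mathrm Er_j$, which integrates to zero. Hence
$$\sum_j\int|\kappa_j|\,dy\le\Lambda:=2K^2\sqrt\Gamma/s.$$

**Step 3.** We construct the chain. Let $\bar H_{jl}$ and $\bar\kappa_j$ be the integrals of $H_{jl}$ and $\kappa_j$ against $\psi'$. Choose a positive probability vector $\pi$ with
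$$\pi_j\ge\frac{\mathrm ER_j}{3K}+\frac{|\bar\kappa_j|}{3\Lambda},$$
and define $(\mathcal Lf)_j=\pi_j^{-1}\sum_l\bar H_{jl}(f_j-f_l)$. The total jump rates are at most $3\Lambda+3K/\theta=:1/\tau_0$. So $Q=\mathrm{Id}-\tau_0\mathcal L$ is a transition matrix, and it is reversible for $\pi$. By (13) and (14),
$$(\mathcal Lw)_j=\frac{\mathrm E[gR_j]}{\pi_j}+\frac{\bar\kappa_jw_j}{\pi_j},\qquad h_\Phi=\sum_j\pi_jw_j(\mathcal Lw)_j-\sum_j\bar\kappa_jw_j^2.\tag{15}$$

The second term of $(\mathcal Lw)_j$ has norm at most $3\Lambda s=6K^2\sqrt\Gamma$. The first term equals $3K\,\mathrm E[g\chi\mid j]$ in the following experiment. Draw $g$. For each $j$, select $j$ and set $\chi=1$ with probability $R_j(g)/(3K)$. If no index is selected, set $\chi=0$ and draw $j$ so that its overall law is $\pi$.

Put $\tau_m=2^m\tau_0$, $d_m=(\mathrm{Id}-Q^{2^m})w$ and $h_m=\tau_m^{-1}\sum_j\pi_jw_jd_{m,j}$. Then $h_0$ is the first sum in the formula for $h_\Phi$ in (15). Reversibility and the identity $2(\mathrm{Id}-P)-(\mathrm{Id}-P^2)=(\mathrm{Id}-P)^2$ give
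$$h_m-h_{m+1}=\frac1{2\tau_m}\sum_j\pi_jd_{m,j}^2.\tag{16}$$

**Step 4.** Now let $\varepsilon$ be random, and draw $j\sim\pi$ given $\varepsilon$. Put $\omega=(\varepsilon,j)$ and $t=w_j$, and let $t'$ be the point reached after $2^m$ steps of the chain. This pair is exchangeable, and its drift is
$$d_{m,j}=\tau_0\sum_{l<2^m}(Q^l\mathcal Lw)_j.$$
Run the chain for a uniformly distributed number $l<2^m$ of steps, and draw $(g,\chi)$ from its conditional law given the state reached. By Step 3, $g$ is standard Gaussian and
$$d_{m,j}=\tau_m\,\mathrm E[3Kg\chi+\xi\mid\omega],\qquad|\xi|\le6K^2\sqrt\Gamma.$$
For any observation $Y$, Lemma A.2 gives
$$\|\mathrm E[g\chi\mid Y]\|^2\le\|\mathrm E[g\mid Y,\chi]\|^2\le2(I(Y)+\log2).$$
So (9) holds with $\tau=C\tau_m$. Proposition 3.1 and (16) now yield $\mathrm E\langle\varepsilon,h_m-h_{m+1}\rangle\lessapprox\Gamma$. After $O(\log N)$ values of $m$, we have $\tau_m\ge N$ and $|\langle\varepsilon,h_m\rangle|\le2$. Thus $\mathrm E\langle\varepsilon,h_0\rangle\lessapprox\Gamma$.

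The last term of (15) contributes at most $\Lambda\,\mathrm E\max_j|\langle\varepsilon,w_j^2\rangle|$. By the contraction principle and (5), this is at most $C\Gamma$. ∎

## 4. Proofs of Theorems 2.1, 2.2 and 2.3

In this section, constants may also depend on $b$ and $\beta$. The distance $\varrho$ is homogeneous of degree one and convex under mixtures. It does not increase when a common independent vector is added, and $\varrho(U,V)\le\mathrm E|U-V|_\infty$.

Let $\mathcal V$ consist of the vectors $(x-x')/2$ with $x\in\mathcal X$ and $x'\in\mathcal X\cup\{\mu\}$. The *index set* of $V_1,\dots,V_N\in\mathcal V$ is $\mathcal T=\{(V_{1j},\dots,V_{Nj}):j\le p\}$. For any $\Gamma$-regular set and nonnegative weights $y_i$, Dudley's bound gives
$$\mathrm E\max_{t\in\mathcal T}|\langle g,\sqrt y\,t\rangle|\le C\Big(\Gamma\sum_iy_i\Big)^{1/2}.\tag{17}$$

**Lemma 4.1.** *Every index set is $\Gamma_N$-regular, where*
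$$\Gamma_N=C\log^2N\,\Big(1+\sup_{\delta\le1}\delta\min\{v(\delta),N\}\Big).$$
*Under Condition D, for every $N\ge n$ and every absolute constant $c$,*
$$\sum_{k\ge0}2^{-k/2}\,\Gamma_{2^kN}\log^c(2^kN)\lessapprox\sqrt N\Delta_n.\tag{18}$$
*Moreover, let $V_1,\dots,V_N\in\mathcal V$ be independent, with*
$$\sum_i\mathrm EV_{ij}^2\ge b^2N/4\quad\text{for all }j.\tag{19}$$
*There is $c_b>0$, depending only on $b$, such that either $\Gamma_N\ge c_bN$, or $\min_{t\in\mathcal T}|t|^2\ge b^2N/8$ with probability at least $1-e^{-c_bN}$.*

*Proof.* For $\delta\ge1/N$, apply Lemma A.1 to the at most $2N$ points of $\mathcal X$ involved, and discretize the scalar $\mu_j$. For $\delta<1/N$, use $\mathcal N(\mathcal T,\delta)\le(3/\delta)^N$.

For $M\ge n$, definition (2) gives $\Gamma_M\le C\sqrt M\Delta_n\log^2M$. Condition D gives $\Gamma_M\le Cn^{1/\beta}M^{1-1/\beta}\log^2M$. In (18), use the first bound for $k\le C\log N$ and the second for larger $k$. The second part converges geometrically because $\beta<2$.

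Finally, symmetrization, contraction and (17) give $\mathrm E\max_j|\sum_i(V_{ij}^2-\mathrm EV_{ij}^2)|\le C\sqrt{N\Gamma_N}$. The last claim follows from the bounded differences inequality. ∎

We call the situation *degenerate* if $\Gamma_N\ge c_bN$ or $\min_t|t|^2<b^2N/8$. There we use the trivial bound $CN$ for the distance between two multiplier sums of the $V_i$. By Lemma 4.1, its contribution to an $L^q$ norm is at most $C(\Gamma_N+q)$. In the nondegenerate situation, (5) holds by (17).

**Lemma 4.2 (Rademacher-to-Gaussian Comparison).** *Let $\mathcal T$ be $\Gamma$-regular, with $\min_t|t|^2\ge b^2N/8$. Then $|\mathrm E\Phi(\varepsilon)-\mathrm E\Phi(g)|\lessapprox\Gamma$ for all $\Phi\in\mathcal C(\mathcal T)$.*

*Proof.* Let $dM_i=y_i\,dB_i$, where $y_i=1-M_i^2$, $M_i(0)=0$, and the $B_i$ are independent Brownian motions. By Itô's formula, $\mathrm E\sqrt{y_i(u)}=e^{-u/2}$. Thus $\theta(u)=\mathrm Ey_i(u)$ decreases, $\theta(u)\le e^{-u/2}$, and $M(\infty)$ is a Rademacher vector.

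Choose $u_*\le2\log N$ so that $N\theta(u_*)=C_2(\Gamma+\log N)$, with $C_2$ large. If no such $u_*$ exists, the claim is trivial. Put $\Psi(x,y)=\mathrm E\Phi(x+\sqrt y\,g)$. Since $\mathrm E|M_i(\infty)-M_i(u)|=\theta(u)$, the bound (17) gives
$$|\mathrm E\Phi(\varepsilon)-\mathrm E\Psi(M(u_*),y(u_*))|\le N\theta(u_*)+C\sqrt{\Gamma N\theta(u_*)}\lessapprox\Gamma.$$
At time zero, $\Psi(M,y)=\mathrm E\Phi(g)$. It remains to bound the drift of $\Psi(M,y)$ for $u\le u_*$.

We have $\partial_{y_i}\Psi=\frac12\partial_{x_i}^2\Psi$ and $dy_i=-2M_iy_i\,dB_i-y_i^2\,du$. The second derivatives cancel in Itô's formula, and the drift is
$$\sum_i\big(-M_iy_i^2\,\partial_{x_i}^3\Psi+\tfrac12M_i^2y_i^2\,\partial_{x_i}^4\Psi\big).$$
Condition on $M$ and write $g=(g'+g'')/\sqrt2$. Integrate by parts twice in $g''$, and once or twice in $g'$. The drift becomes $\mathrm E\langle z,h_{\Phi'}\rangle$, where
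$$z_i=-2M_i\sqrt{y_i}\,g_i'+\sqrt2M_i^2(g_i'^2-1),\qquad\Phi'(x)=\sqrt2\,\Phi\big(M+\sqrt{y/2}\,(g'+x)\big).$$
Here $\Phi'\in\mathcal C(\sqrt y\,\mathcal T)$. The $z_i$ are independent and centered, and $\mathrm E|z|_\infty\le C\log N$. By symmetrization and contraction, the absolute drift is at most
$$C\log N\ \mathrm E_\varepsilon\sup_{\Phi'\in\mathcal C(\sqrt y\mathcal T)}|\langle\varepsilon,h_{\Phi'}\rangle|.\tag{20}$$

The set $\sqrt y\,\mathcal T$ is $\Gamma$-regular. Apply Chernoff's inequality and a union bound over a cover of $\mathcal T$ at a small fixed scale, which has $e^{C\Gamma}$ elements. For large $C_2$, with probability at least $1-1/N$,
$$\sum_iy_i\le2N\theta(u),\qquad\min_{t\in\mathcal T}\sum_iy_it_i^2\ge b^2N\theta(u)/32\ge1.$$
On this event, (17) shows that $\sqrt y\,\mathcal T$ satisfies (5), so (20) is $\lessapprox\Gamma$ by Theorem 3.1. Off this event, (20) is at most $CN\log N$. Integrate over $u\le u_*$. ∎

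**Lemma 4.3 (Gaussian-to-Gaussian Comparison).** *Assume Condition D. Let $N\ge n$, and let $V_1,\dots,V_N\in\mathcal V$ be independent and satisfy (19). Let $\hat\varrho$ be the distance $\varrho$ between the centered Gaussian laws with covariances $\sum_iV_iV_i^\top$ and $\sum_i\mathrm EV_iV_i^\top$. Then $(\mathrm E\hat\varrho^{\,q})^{1/q}\lessapprox q\sqrt N\Delta_n$ for all $q\ge1$.*

*Proof.* First fix an index set $\mathcal T$, a sign vector $z$ and $\Phi\in\mathcal C(\mathcal T)$. For $Z_u=\sqrt{1-u}\,g+\sqrt{u(1+z)}\,g'$, we have
$$\frac d{du}\mathrm E\Phi(Z_u)=\frac1{2(1-u)}\sum_iz_i\,\mathrm E[(g_i^2-1)\Phi(Z_u)].$$
Given $g'$, the map $g\mapsto(1-u)^{-1/2}\Phi(Z_u)$ belongs to $\mathcal C(\mathcal T)$. Integrating in $u$ gives
$$|\mathrm E\Phi(\sqrt{1+z}\,g)-\mathrm E\Phi(g)|\le\sup_{\Phi'\in\mathcal C(\mathcal T)}|\langle z,h_{\Phi'}\rangle|.\tag{21}$$

Next let $V_{i1}=V_i,V_{i2},\dots$ be independent copies of $V_i$, and put $\hat\Sigma_k=2^{-k}\sum_i\sum_{l\le2^k}V_{il}V_{il}^\top$. Pair copy $l$ with copy $l+2^{k-1}$, and swap each pair at random. This does not change the joint law. After the swap, $\hat\Sigma_{k-1}$ is the sum that defines $\hat\Sigma_k$, reweighted by $1+z$ with $z=(\varepsilon,-\varepsilon)$.

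Apply (21), treat the two halves of $z$ separately, and use Theorem 3.1 with the Kahane–Khintchine inequality. Including the degenerate case, the distance between $N(0,\hat\Sigma_{k-1})$ and $N(0,\hat\Sigma_k)$ has $L^q$ norm at most
$$Cq\,2^{-k/2}\,\Gamma_{2^kN}\log^c(2^kN).$$
Since $\hat\Sigma_k\to\sum_i\mathrm EV_iV_i^\top$, the claim follows from (18). ∎

*Proof of Theorem 2.1.* Let $\Sigma$ be the covariance of $G$. Let $X_i^{(1)}=X_i,X_i^{(2)},\dots$ be independent copies of $X_i$, and put
$$A_k=2^{-k}\sum_i\sum_{l\le2^k}(X_i^{(l)}-\mu).$$
Pair the copies as in the last proof, and let $V_1,\dots,V_N$ be the $N=2^{k-1}n$ half-differences within pairs. They satisfy (19). Random swaps leave $A_k$ unchanged, so $A_{k-1}$ has the law of $A_k+2^{1-k}\sum_r\varepsilon_rV_r$.

Condition on all the copies. Lemma 4.2 replaces $\varepsilon$ by $g$, and Lemma 4.3 then replaces the conditional covariance by its mean $2^{-k}n\Sigma$. The shift by $A_k$ is harmless because $\varrho$ is uniform in $a$. Thus, for an independent $G_k\sim N(0,2^{-k}n\Sigma)$,
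$$\varrho(A_{k-1},A_k+G_k)\le C2^{-k/2}\sqrt n\,\Delta_n\log^c(2^kn).$$
Sum over $k\ge1$. We have $A_0=\sqrt nS_n$, $A_k\to0$ and $\sum_kG_k\sim N(0,n\Sigma)$. Dividing by $\sqrt n$ completes the proof. ∎

*Proof of Theorem 2.2.* By Theorem 2.1, it suffices to compare $S_n^*$ with $G$. Symmetrization, (17) and the bounded differences inequality give
$$\sqrt n\,|\bar X_n-\mu|_\infty\le C\sqrt{\Gamma_n}\tag{22}$$
with probability at least $1-1/(4n)$. On this event, replacing $\bar X_n$ by $\mu$ in a multiplier bootstrap costs at most $|\bar X_n-\mu|_\infty\le C\Gamma_n/\sqrt n$.

For Gaussian weights, apply Lemma 4.3 to $V_i=(X_i-\mu)/2$ with $q=\log(4n)$, and then use Markov's inequality.

It remains to compare the other two bootstraps with the Gaussian one. If $\Gamma_n/n$ exceeds a small constant depending on $b$, the trivial bound $C\sqrt n$ suffices. Otherwise, Lemma 4.1 and (22) show that all sample variances are at least $b^2/4$, with probability at least $1-1/(2n)$. For Rademacher weights, apply Lemma 4.2. For the empirical bootstrap, apply Theorem 2.1 to the empirical distribution, which is supported in $\mathcal X$. ∎

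*Proof of Theorem 2.3.* **Step 1.** For the upper bound, replace $X_i$ by $(X_i+\varepsilon_i\mathbf 1)/2$ and $a$ by $a/2$. Both expected maxima are halved, and Condition M holds with $b=1/2$. A shattered set cannot contain both $(x+\mathbf 1)/2$ and $(x-\mathbf 1)/2$, so the new fat-shattering dimension is at most $v(2\delta)$. Apply Theorem 2.1.

**Step 2.** For the lower bound, fix $\delta$ and write $v=v(\delta)$. We may assume $\delta\ge n^{-2/(2-\beta)}$ and $v\ge C\log^2n$, since otherwise this $\delta$ contributes at most $C\log^2n/\sqrt n$ to (2). We first extract a nearly exact cube.

Take $v$ shattered points and round their coordinates to a grid of mesh $\delta/20$, which has $q\le43/\delta$ values. The shattering indices give $2^v$ words of length $v$, any two of which differ by at least $\delta$ at some position. A *cube* is a set of positions, together with two grid values at distance at least $\delta$ for each position. A family of words *contains* the cube if it realizes every combination of these values.

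Put $Q=3vq^2$. We claim that any $Q^k$ of our words contain at least $2^k$ cubes, counting the empty one. This is clear for $k=0$. For $k\ge1$, split the words into pairs and apply the pigeonhole principle. We obtain a position $i$ and two subfamilies, each of size at least $Q^{k-1}$, that are constant at $i$ with values at least $\delta$ apart. By induction, each contains $2^{k-1}$ cubes, none involving $i$. A cube contained in both also extends to a cube involving $i$. This proves the claim.

There are at most $Q^m$ cubes with at most $m$ positions, and $\log Q\le C\log n$. Hence our words contain a cube on points $x_0,\dots,x_m$, where $m\ge v/(C\log^2n)$ and $m\ge1$. Fixing the value at $x_0$, we obtain indices $j(\sigma)$, $\sigma\in\{-1,1\}^m$, and numbers $c_l$ and $h_l\ge\delta/2$ such that
$$|x_{l,j(\sigma)}-x_{0,j(\sigma)}-c_l-\sigma_lh_l|\le h_l/10,\qquad l=1,\dots,m.$$

**Step 3.** Put $\lambda=\min(1/100,n/m)$. Give mass $\lambda/n$ to each of $x_1,\dots,x_m$, and the remaining mass to $x_0$. Set $a_j=0$ on the indices $j(\sigma)$, and let $a_j\to-\infty$ elsewhere. If $N_l$ counts the observations equal to $x_l$, then
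$$\sqrt nS_n=\sum_{l=1}^m(N_l-\lambda)(x_l-x_0).$$
The vector $\sqrt nG$ has the same form, with $N_l-\lambda$ replaced by jointly Gaussian variables $Z_l\sim N(0,\lambda(1-\lambda/n))$. The terms involving $c_l$ have mean zero. Also, $\mathrm E|N_l-\lambda|\le2\lambda\le0.2\sqrt\lambda$, while $\mathrm E|Z_l|\ge0.79\sqrt\lambda$. Therefore
$$\sqrt n\,\mathcal E_n(\mathcal X)\ge\sum_lh_l\big(0.9\,\mathrm E|Z_l|-1.1\,\mathrm E|N_l-\lambda|\big)\ge0.2\,\delta m\sqrt\lambda.$$
It follows that $\mathcal E_n(\mathcal X)\ge\delta\min\{v/\sqrt n,\sqrt v\}/(C\log^2n)$. Take the supremum over $\delta$. ∎

## Appendix. Other Useful Lemmas

Symmetrization, contraction, Dudley's bound and the Kahane–Khintchine inequality can be found in [13]. Prékopa's theorem is used in the form that a convolution of log-concave functions is log-concave.

**Lemma A.1 (Covering Numbers [1]).** *There are absolute constants $c,C>0$ such that, for all $x_1,\dots,x_N\in\mathcal X$ and $\delta\le1$, the set $\mathcal T=\{(x_{1j},\dots,x_{Nj}):j\le p\}$ satisfies*
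$$\log\mathcal N(\mathcal T,\delta)\le C\big(1+\min\{v(c\delta),N\}\big)\log^2(2N/\delta).$$

**Lemma A.2 (Entropy Inequality).** *Let $P$ be the law of $\varepsilon$, or a law with a log-concave density with respect to $\gamma$. For every law $Q$, the means of $P$ and $Q$ are at Euclidean distance at most $\sqrt{2\,\mathrm{KL}(Q\|P)}$. In particular, for $\xi=\varepsilon$ or $\xi=g$, the quantity $\|\mathrm E[\xi\mid Y]\|^2$ is at most twice the mutual information of $\xi$ and $Y$.*

This follows from the variational formula for relative entropy, since such laws satisfy $\mathrm Ee^{\langle u,\xi-\mathrm E\xi\rangle}\le e^{|u|^2/2}$; see [3].

**Lemma A.3 (Transportation Inequality [18]).** *For every law $Q$ on $\mathbb R^N$, there is a coupling of $U\sim Q$ and $g\sim\gamma$ with $\mathrm E|U-g|^2\le2\,\mathrm{KL}(Q\|\gamma)$.*
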